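\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\inv}{^{-1}}
\newcommand{\Ab}{\operatorname{Ab}}

\title{Hyperbolic groups with finitely generated positive cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a non-elementary hyperbolic group with a positive cone that is generated, as a semigroup, by two elements. This answers a question of Antol\'in, Rivas and Su, who asked only for a regular positive cone. It also shows that the quasi-geodesic hypothesis cannot be removed from Su's theorem on acylindrically hyperbolic groups. For every $k\geq 2$ we obtain infinitely many hyperbolic groups with a positive cone of rank $k$. We prove that a regular positive cone language of a non-elementary hyperbolic group is at least exponentially distorted, and that this bound is attained. Finally, we construct regular positive cones for infinitely many closed hyperbolic $3$-manifold groups.

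\medskip
\noindent\textbf{Keywords:} Left-orderable groups, hyperbolic groups, finitely generated positive cones, regular positive cones, isolated left-orders.
\end{abstract}

\maketitle

\section{Overview}

\subsection{Problem summary}

A \emph{positive cone} of a group $G$ is a subsemigroup $P$ such that
$$G=P\sqcup P\inv\sqcup\{1\}.$$
It determines a left-invariant total order, in which $g\prec h$ when $g\inv h\in P$. Suppose that $X$ is a finite symmetric generating set of $G$, with evaluation map $\pi\colon X^*\to G$. A language $L\subseteq X^*$ with $\pi(L)=P$ is a \emph{positive cone language}, and $P$ is \emph{regular} if $L$ can be chosen regular. The simplest regular cones are the finitely generated semigroups $P=\langle s_1,\dots,s_k\rangle^+$. The least possible $k$ is the \emph{rank} of $P$. The order defined by such a cone is isolated in the space of left-orders, because no other order makes $s_1,\dots,s_k$ positive.

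In negative curvature, a series of results rules out regular cones. In 2003, Calegari \cite{Cal} gave an argument that closed hyperbolic $3$-manifold groups have no regular positive cone language made of geodesics. In 2017, Hermiller and \v{S}uni\'c \cite{HS} proved that non-trivial free products have no regular positive cone at all. Alonso, Antol\'in, Brum and Rivas \cite{AABR} proved the same for non-abelian limit groups, which include the orientable hyperbolic surface groups. The result covering the widest class of groups is the following.

\begin{thm}[Su \cite{Su20,Su25}]\label{thm:su}
If $G$ is finitely generated and acylindrically hyperbolic, then no regular positive cone language of $G$ consists of uniformly quasi-geodesic words.
\end{thm}

Antol\'in, Rivas and Su \cite[Section 1]{ARS} asked whether any non-elementary hyperbolic group has a regular positive cone. We show that one does, and that the cone can even have rank $2$.

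\subsection{Main results}

\begin{thm}[See Section \ref{sec:hyp}]\label{thm:main}
Let $c=ba^3ba^2ba^2ba^3b$. The one-relator group
$$G=\langle a,b\mid a=c\,aba^2ba^3ba\,c\rangle$$
is a non-elementary hyperbolic group of the form $F_3\rtimes\bZ$, and $\langle a,b\rangle^+$ is a positive cone of $G$. In particular, $G$ has a left-order that is both regular and isolated.
\end{thm}

Finitely generated positive cones were previously known for braid groups \cite{DD}, for the groups $\langle a,b\mid a=ba^nb\rangle$ \cite{Nav}, for various amalgams over cyclic subgroups \cite{Ito,Deh}, and for $F_n\times\bZ$ with $n$ even \cite{Su25,Su26}. To our knowledge, no earlier example is non-elementary hyperbolic.

A 2011 problem of Navas \cite{Nav} asks for infinitely many groups with a positive cone of prescribed rank. Su \cite{Su20,Su25} solved it using finite index subgroups of $\langle a,b\mid a=ba^nb\rangle$, all of which contain $\bZ^2$. We solve it among hyperbolic groups. The range of $k$ below is complete, as a group with a cone of rank $1$ is cyclic.

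\begin{thm}[See Section \ref{sec:rank}]\label{thm:rank}
For every $k\geq2$, there are infinitely many pairwise non-isomorphic non-elementary hyperbolic groups with a positive cone of rank exactly $k$.
\end{thm}

Since the quasi-geodesic hypothesis of Theorem \ref{thm:su} cannot be dropped, we ask how far it can be weakened. The \emph{distortion} of a positive cone language $L$ is
$$\Delta_L(n)=\max_{g\in P,\ |g|\leq n}\ \min\{|w| : w\in L,\ \pi(w)=g\}.$$
A quasi-geodesic language has at most linear distortion. For hyperbolic groups, the true threshold is exponential.

\begin{thm}[See Section \ref{sec:dist}]\label{thm:dist}
Let $L$ be a regular positive cone language of a non-elementary hyperbolic group. Then there is $\lambda>1$ such that $\Delta_L(n)\geq\lambda^n$ for all large $n$. For the group of Theorem \ref{thm:main} and $L=\{a,b\}^+$, there is also $C$ such that $\Delta_L(n)\leq C^n$ for all $n\geq1$.
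\end{thm}

Lastly, the geodesic hypothesis is necessary in Calegari's original setting too.

\begin{thm}[See Section \ref{sec:anosov}]\label{thm:anosov}
Let $M$ be a closed $3$-manifold with an Anosov flow whose weak stable foliation is $\bR$-covered and transversely orientable. Then $\pi_1(M)$ has a regular positive cone. This applies to the closed hyperbolic manifolds obtained by $n$-surgery on the figure-eight knot, for all integers $n$ with $|n|\geq5$.
\end{thm}

\subsection{Structure of the paper}

Section \ref{sec:back} collects elementary facts about one-relator monoids $\langle a,b\mid a=W\rangle^+$. Section \ref{sec:crit} gives a condition on $W$, which can be checked by inspection, under which $\langle a,b\rangle^+$ is a positive cone. In Section \ref{sec:fam} we find words that satisfy this condition and define hyperbolic groups. Section \ref{sec:dist} treats distortion. Section \ref{sec:anosov} is independent of the others.

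The closest earlier work is that of Dehornoy \cite{Deh}. He studied presentations of this shape, reduced the orderability of the monoid to the existence of common multiples, and obtained common multiples from \emph{dominating} elements. We follow his strategy. The new ingredients are the splitting sets of Definition \ref{def:split}, which give domination without any power of $a$ having to commute with $b$, and the words of Section \ref{sec:words}.

\section{Background on the relation $a=W$}\label{sec:back}

Throughout Sections \ref{sec:back} and \ref{sec:crit}, a \emph{word} is an element of $\{a,b\}^*$, and $W$ is a word of length $K\geq2$ which begins and ends with $b$. We put
$$G_W=\langle a,b\mid a=W\rangle.$$

An \emph{expansion} replaces one letter $a$ of a word by $W$. A \emph{move} is an expansion or its inverse. A \emph{descendant} of $u$ is a word obtained from $u$ by zero or more expansions. A descendant of a concatenation $uv$ is a descendant of $u$ followed by a descendant of $v$.

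We write $u\equiv_m v$ if $u$ and $v$ are joined by at most $m$ moves, and $u\equiv v$ if this holds for some $m$. We write $u\sqsubseteq_m v$ if $uu'\equiv_m v$ for some word $u'$. We call $m$ the \emph{cost}; it is tracked only for the sake of Theorem \ref{thm:dist}. The relation $\sqsubseteq$ is transitive, with costs adding, and is preserved by concatenation on the left. If $u$ is a prefix of $v$, then $u\sqsubseteq_0v$.

The next lemma is essentially known: see Adian \cite{Adi} for cancellation, and Dehornoy's Main Lemma \cite{Deh} for part (2). We include a proof that records costs.

\begin{lem}\label{lem:moves}
\leavevmode
\begin{enumerate}
\item If $u\equiv_m v$, then $u$ and $v$ have a common descendant, reached using at most $m$ expansions in total.
\item If $u\sqsubseteq_m w$ and $v$ is a prefix of $w$, then there is a word $r$ with $|r|\leq|w|+mK$ such that $ur\equiv v$ or $vr\equiv u$.
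\item If $tu\equiv_m tv$ or $ut\equiv_m vt$, then $u\equiv_m v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that in a chain of moves from $u$ to $v$, an inverse expansion is followed by an expansion. Then some word of the chain is expanded in two ways. If the same letter is expanded, we delete both moves. Otherwise the two expansions commute, and we replace the pair by an expansion followed by an inverse expansion. After finitely many such changes, all expansions come before all inverse expansions.

(2) Let $uu'\equiv_m w$. By (1), $uu'$ and $w$ have a common descendant of length at most $|w|+mK$. It has one prefix which is a descendant of $u$, and one which is a descendant of $v$. The longer of these is the shorter followed by a word $r$, as required.

(3) By symmetry, we treat only $tu\equiv_m tv$. We induct on $m$, the case $m=0$ being clear. For a given $m$, it suffices to cancel one letter at a time, so assume that $t$ is a letter. Take a common descendant $w$ as in (1). If neither sequence of expansions touches the first letter, we delete that letter throughout.

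Otherwise $t=a$ and $w$ begins with $b$, so both sequences expand the first letter. We may perform this expansion first in both. Then $Wu\equiv_{m-2}Wv$, and the induction hypothesis applies.
\end{proof}

\section{Constructing positive cones of rank two}\label{sec:crit}

\subsection{Splitting sets}

\begin{defn}[Splitting set]\label{def:split}
A set $\Pi$ of non-empty words is a \emph{splitting set} for $W$ if
\begin{enumerate}
\item $ba^d\in\Pi$ for some $d\geq0$;
\item for every $q\in\Pi$, we have $W=q\,a\,q^\dagger$ letter for letter, where $q^\dagger$ is a concatenation of elements of $\Pi$.
\end{enumerate}
\end{defn}

\begin{ex}[Klein bottle group]
The set $\{b\}$ is a splitting set for $W=bab$.
\end{ex}

\begin{ex}\label{ex:main}
Let $W$ be the word of Theorem \ref{thm:main}. The exponents of $a$ between its consecutive letters $b$ are
$$3,2,2,3,1,2,3,1,3,2,2,3.$$
The words $q_1=ba^2$, $q_2=ba^3ba$ and $q_3=c$ form a splitting set, since
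$$W=q_1\cdot a\cdot q_1q_1q_2q_1q_2q_3=q_2\cdot a\cdot q_1q_2q_1q_2q_3=q_3\cdot a\cdot q_1q_2q_3.$$
\end{ex}

For the Klein bottle group, the relation $bab=a$ lets us push $b$ through any even power of $a$. A splitting set lets us do the same with $ba^d$, although the word being pushed may grow at each step.

\begin{lem}[Domination]\label{lem:dom}
Suppose that $W$ has a splitting set. Then for every $n\geq0$ and every word $u$,
$$ba^n\sqsubseteq_{K^{n+1}}a^{n+1}\qquad\text{and}\qquad ua^n\sqsubseteq_{K^{n+|u|+1}}a^{n+|u|}.$$
\end{lem}

\begin{proof}
For a product $v=q_1\cdots q_r$ of elements of $\Pi$, put $v^\dagger=q_r^\dagger\cdots q_1^\dagger$. This is a product of at most $Kr$ elements of $\Pi$. Working from the middle outwards, we get $vav^\dagger\equiv_r a$.

Let $u_0=ba^d\in\Pi$ and $u_{j+1}=u_j^\dagger$. Then
\begin{equation}\label{eq:dagger}
u_j\,a\,u_{j+1}\equiv_{K^j}a\qquad(j\geq0).
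\end{equation}
Applying \eqref{eq:dagger} for $j+1$ and then for $j$ gives
$$u_ja^2\equiv u_ja\,u_{j+1}au_{j+2}\equiv a^2u_{j+2}.$$
Hence, for every even $e\geq0$,
$$u_0a^{e+1}u_{e+1}\equiv a^eu_eau_{e+1}\equiv a^{e+1}.$$
Here \eqref{eq:dagger} has been used once for each $j\leq e$, so the cost is at most $K^{e+1}$.

Given $n$, let $e$ be the even number among $n-1$ and $n$. Then $ba^n$ is a prefix of $u_0a^{e+1}$, and $a^{e+1}$ is a prefix of $a^{n+1}$. This proves the first claim. The second follows by absorbing the letters of $u$ one at a time, starting from the last.
\end{proof}

\subsection{A criterion for positive cones}

\begin{thm}\label{thm:crit}
Suppose that both $W$ and its reversal have splitting sets. Then $P=\langle a,b\rangle^+$ is a positive cone of $G_W$. Moreover, there is $C$ such that every $g\in P$ with $|g|\leq n$ is represented by a word in $\{a,b\}^+$ of length at most $C^n$.
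\end{thm}

\begin{proof}
We first show that $1\notin P$. The monoid $\{a,b\}^*/{\equiv}$ is cancellative by Lemma \ref{lem:moves}(3). By Lemma \ref{lem:dom}, any two of its elements have a power of $a$ as a common right multiple. Ore's theorem \cite[Theorem 1.23]{CP} says that a monoid with these two properties embeds in a group. The embedding factors through $G_W$, so the monoid embeds in $G_W$. A non-empty word is never equivalent to the empty word. Thus $1\notin P$, and so $P\cap P\inv=\emptyset$.

It remains to show that each $g\neq1$ with $|g|\leq n$ is equal to $r$ or $r\inv$, for a word $r$ of length at most $C^n$. Applying Lemma \ref{lem:dom} to the reversal of $W$, and reversing back, we obtain words $c_i$ with
\begin{equation}\label{eq:mirror}
c_i\,a^ib\equiv_{K^{i+1}}a^{i+1}\qquad(i\geq0).
\end{equation}
Write $W=bW'$. Since $b=a(W')\inv$ in $G_W$, we have
$$g=s_l\cdots s_1,\qquad s_i\in\{a,a\inv,b\inv\},\qquad l\leq Kn.$$

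Put $N_i=Ki+1$. We construct words $v_0,\dots,v_l$ such that
$$v_i=a^is_i\cdots s_1\ \text{ in }G_W\qquad\text{and}\qquad v_i\sqsubseteq_{m_i}a^{N_i},$$
where $m_0=0$ and $m_{i+1}=m_i+3K^{N_{i+1}}$. Let $v_0$ be empty. Given $v_i$, there are three cases.

\begin{description}
\item[Case 1: $s_{i+1}=a\inv$] Take $v_{i+1}=v_i$.
\item[Case 2: $s_{i+1}=a$] Take $v_{i+1}=a^2v_i$. Then $v_{i+1}\sqsubseteq_{m_i}a^{N_i+2}$, and $N_i+2\leq N_{i+1}$.
\item[Case 3: $s_{i+1}=b\inv$] Take $v_{i+1}=c_iv_i$. This represents the right element, because $a^{i+1}b\inv=c_ia^i$ by \eqref{eq:mirror}. As $N_i>i$, we may expand the $(i+1)$st letter of $a^{N_i}$. Using \eqref{eq:mirror} and then Lemma \ref{lem:dom}, we get
\begin{align*}
v_{i+1}\ &\sqsubseteq_{m_i}\ c_ia^{N_i}\ \equiv_1\ c_ia^ib\,W'a^{N_i-i-1}\\
&\equiv_{K^{i+1}}\ a^{i+1}W'a^{N_i-i-1}\ \sqsubseteq_{K^{N_{i+1}}}\ a^{N_i+K-1}.
\end{align*}
The last word is a prefix of $a^{N_{i+1}}$, and the total cost is at most $m_{i+1}$.
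\end{description}

Finally, $v_l\sqsubseteq_{m_l}a^{N_l}$ and $a^l$ is a prefix of $a^{N_l}$. Lemma \ref{lem:moves}(2) gives a word $r$ with $a^lr\equiv v_l$ or $v_lr\equiv a^l$. Therefore $g=a^{-l}v_l$ is equal to $r$ or $r\inv$. Since $l\leq Kn$, the bound $|r|\leq N_l+m_lK$ is at most $C^n$, for some $C$ depending only on $K$.
\end{proof}

\section{Families of hyperbolic groups with finitely generated positive cones}\label{sec:fam}

\subsection{A family of words}\label{sec:words}

\begin{defn}[Admissible word]
A word $U=U(y,z)\in\{y,z\}^*$ is \emph{admissible} if
$$U=y^pz\,V\,yz^p,$$
where $p\geq2$, and $V$ begins with $y$, ends with $z$, and contains neither $y^p$ nor $z^p$. Given such a $U$, we define
$$x_0=ba^2,\qquad x_1=aba,\qquad x_2=a^2b,\qquad W_U=x_0\,U(x_1,x_2)\,a\,x_2.$$
\end{defn}

The word $W_U$ begins and ends with $b$. We write $G_U$ for $G_{W_U}$.

\begin{ex}\label{ex:U}
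Taking $p=3$ and $V=y^2z$ gives $U=y^3zy^2zyz^3$. Substituting, we find that $W_U$ is the word of Example \ref{ex:main}.
\end{ex}

\begin{prop}\label{prop:split}
If $U$ is admissible, then both $W_U$ and its reversal have splitting sets. Hence $\langle a,b\rangle^+$ is a positive cone of $G_U$.
\end{prop}

\begin{proof}
We have $x_1a=ax_0$ and $x_2a=ax_1$ letter for letter. So every factorisation $U=U'U''$ gives an equality of words
\begin{equation}\label{eq:slide}
W_U=x_0U'(x_1,x_2)\cdot a\cdot U''(x_0,x_1)x_2.
\end{equation}
Let
$$\Pi=\{x_0x_1^j:0\leq j<p\}\cup\{x_0x_1^px_2\}.$$
This set contains $ba^2$. Its elements are the words $x_0U'(x_1,x_2)$, where $U'$ is $y^j$ with $j<p$, or $y^pz$. In each case $U''$ begins with $y$, and every maximal run of letters $z$ in it has length less than $p$, apart from the last. Thus $U''$ is a product of blocks $yz^j$ with $0\leq j<p$, followed by $yz^p$. It follows that $U''(x_0,x_1)x_2$ is a product of elements of $\Pi$. By \eqref{eq:slide}, $\Pi$ is a splitting set.

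Reversal exchanges $x_0$ with $x_2$ and fixes $x_1$. By \eqref{eq:slide} with $U'$ empty, the reversal of $W_U$ is therefore $W_{\bar U}$, where $\bar U$ is obtained by reversing $U$ and exchanging $y$ with $z$. The word $\bar U$ is again admissible. Theorem \ref{thm:crit} completes the proof.
\end{proof}

\subsection{Hyperbolicity}\label{sec:hyp}

We use two theorems about an automorphism $\varphi$ of a free group $F$ of finite rank. Recall that $\varphi$ is \emph{fully irreducible} if no positive power preserves the conjugacy class of a proper non-trivial free factor. It is \emph{atoroidal} if no positive power fixes a non-trivial conjugacy class.

\begin{thm}[Bestvina--Handel {\cite[Theorem 4.1]{BH}}]\label{thm:BH}
If $\varphi$ is fully irreducible and fixes a non-trivial conjugacy class, then its outer class is induced by a homeomorphism of a compact surface with exactly one boundary component.
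\end{thm}

\begin{thm}[Brinkmann \cite{Bri}]\label{thm:Bri}
If $\varphi$ is atoroidal, then $F\rtimes_\varphi\bZ$ is hyperbolic.
\end{thm}

\begin{prop}\label{prop:hyp}
Let $U$ be admissible, with $\alpha$ letters $y$ and $\beta$ letters $z$. Then $G_U\cong F_3\rtimes\bZ$. If $\alpha\neq\beta$, then $G_U$ is non-elementary hyperbolic.
\end{prop}

\begin{proof}
On the free group $F$ with basis $x_0,x_1,x_2$, define an automorphism by
$$\varphi(x_0)=x_1,\qquad\varphi(x_1)=x_2,\qquad\varphi(x_2)=\bigl(x_0U(x_1,x_2)\bigr)\inv.$$
The group $F\rtimes_\varphi\bZ$ has generators $x_0,x_1,x_2,a$ and relations $ax_ia\inv=\varphi(x_i)$. Put $b=x_0a^{-2}$. The first two relations become $x_1=aba$ and $x_2=a^2b$, and the third becomes $a=W_U$. Thus $G_U\cong F\rtimes_\varphi\bZ$.

The characteristic polynomial of $\varphi$ on $H_1(F;\bQ)$ is
$$f(T)=T^3+\beta T^2+\alpha T+1.$$
Suppose that $\alpha\neq\beta$. Then $f(1)>0$ and $f(-1)=\beta-\alpha\neq0$, so $f$ is irreducible over $\bQ$. Let $\mu$ be a root of $f$, and let $n\geq1$. If the algebraic unit $\mu^n$ were rational, it would be $\pm1$. This is impossible, as no root of unity has degree $3$. Since $\bQ(\mu)$ has prime degree, $\mu^n$ has degree $3$. Therefore
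\begin{equation}\label{eq:irr}
\text{no positive power of $\varphi$ preserves a proper non-zero subspace of $H_1(F;\bQ)$.}
\end{equation}
In particular, all positive powers of $\varphi$ are fully irreducible.

Suppose that $\varphi^n$ fixes a non-trivial conjugacy class. By Theorem \ref{thm:BH}, it is induced by a homeomorphism of a compact surface with one boundary component. This surface is non-orientable, because its fundamental group has odd rank. Its boundary is then non-zero in rational homology, being twice the sum of the three standard generators. The homeomorphism preserves this class up to sign, contradicting \eqref{eq:irr}.

Hence $\varphi$ is atoroidal, and $G_U$ is hyperbolic by Theorem \ref{thm:Bri}. It is non-elementary since it contains $F_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The word $U$ of Example \ref{ex:U} has $\alpha=6$ and $\beta=5$. Apply Propositions \ref{prop:split} and \ref{prop:hyp}.
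\end{proof}

\subsection{Finite index subgroups with positive cones of higher rank}\label{sec:rank}

We now adapt the method of Su \cite{Su20,Su25}. We pass to the kernel of a map onto a finite cyclic group, bound the rank of its cone from above by a transversal of powers of $b$, and bound it from below by homology.

\begin{lem}\label{lem:upper}
Let $U$ be admissible, let $P=\langle a,b\rangle^+\subset G_U$, and let $m\geq1$. Suppose that $a\mapsto0$, $b\mapsto1$ defines a homomorphism $G_U\to\bZ/m\bZ$, with kernel $H$. Then the positive cone $P\cap H$ of $H$ is generated by the $m+1$ elements
$$b^m,\qquad b^{-i}ab^i\quad(0\leq i<m).$$
\end{lem}

\begin{proof}
Write $W_U=bat$, where $t$ is a positive word. Then $b\inv a=at$, so $b^{-i}a=at^i$ for $i\geq0$. Thus the listed elements lie in $P\cap H$.

Conversely, let $w=b^{n_0}ab^{n_1}\cdots ab^{n_r}$ be a positive word representing an element of $H$. For $0\leq j\leq r+1$, choose $i_j\in\{0,\dots,m-1\}$ congruent to $-(n_0+\dots+n_{j-1})$ modulo $m$. In particular, $i_0=i_{r+1}=0$. Put $d_j=n_j-i_j+i_{j+1}$. Then
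$$w=b^{d_0}(b^{-i_1}ab^{i_1})b^{d_1}\cdots(b^{-i_r}ab^{i_r})b^{d_r}.$$
Each $d_j$ is a multiple of $m$ greater than $-m$, and is therefore non-negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $m=k-1$, and let $s\geq2$ be any integer such that $m$ divides $s+5$. Take
$$p=2(s+5),\qquad V=y^szy^2z^2y^sz,\qquad U=y^pz\,V\,yz^p.$$
This word is admissible, and $\alpha-\beta=2s-2\neq0$. So $G_U$ is non-elementary hyperbolic, with positive cone $P=\langle a,b\rangle^+$.

Put $x_3=a^3ba\inv$, so that $x_i=a^iba^{2-i}$ for $0\leq i\leq3$. The relator $W_Ua\inv$ is
$$x_0U(x_1,x_2)x_3=x_{i_1}\cdots x_{i_\ell},\qquad\ell=6(s+5).$$
Using exponents for repetition, the sequence $(i_1,\dots,i_\ell)$ is
$$0,\ 1^p,\ 2,\ 1^s,\ 2,\ 1,\ 1,\ 2,\ 2,\ 1^s,\ 2,\ 1,\ 2^p,\ 3.$$
In terms of $a$ and $b$, the relator is $ba^{e_1}\cdots ba^{e_\ell}$, where $e_j=2+i_{j+1}-i_j$ and $j$ is read modulo $\ell$. Since $m$ divides $\ell$, Lemma \ref{lem:upper} applies. It gives a subgroup $H$ of index $m$, with a positive cone $P\cap H$ of rank at most $m+1$. The group $H$ is non-elementary hyperbolic, as it has finite index.

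\emph{The rank is exactly $m+1$.} For $\gamma\in\bZ/m\bZ$, let $I_\gamma$ be the sum of the $i_j$ with $j\equiv\gamma\pmod m$. We claim that every $I_\gamma$ is even. As $2m$ divides $p$, deleting the blocks $1^p$ and $2^p$ changes neither the residues of the other positions nor the parities of the $I_\gamma$. Modulo $2$, what remains consists of two copies of the sequence
$$0,\ 0,\ 1^s,\ 0,\ 1,\ 1.$$
The length $s+5$ of this sequence is a multiple of $m$, which proves the claim. Consequently
$$\sum_{j\equiv\gamma}e_j=2\ell/m+I_{\gamma+1}-I_\gamma$$
is even for every $\gamma$.

Consider the cover of the presentation complex corresponding to $H$. Its $1$-skeleton is a cycle of $m$ edges labelled $b$, with a loop labelled $a$ at each vertex. The boundary of each $2$-cell runs $\ell/m$ times over every $b$-edge, and $\ell/m$ is even. By the computation above, it also runs an even number of times over every $a$-loop. So all these boundaries vanish modulo $2$, and
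$$H_1(H;\bZ/2\bZ)\cong(\bZ/2\bZ)^{m+1}.$$
A generating set of $P\cap H$ generates $H$ as a group, so it has at least $m+1=k$ elements.

\emph{There are infinitely many isomorphism types.} We have $\Ab(G_U)\cong\bZ\oplus\bZ/\ell\bZ$, with the second factor generated by $x_0$. The transfer $\Ab(G_U)\to\Ab(H)$, followed by the natural map $\Ab(H)\to\Ab(G_U)$, is multiplication by $m$. The transfer of $x_0$ is therefore a torsion element of order at least $\ell/m$. Hence the order of the torsion subgroup of $\Ab(H)$ tends to infinity with $s$.
\end{proof}

\section{Distortion of regular positive cone languages}\label{sec:dist}

The lower bound in Theorem \ref{thm:dist} is a quantitative version of an argument from \cite{HS,AABR}. Accepted words stay close to the positive cone, so they must go around large balls of negative elements.

\begin{lem}\label{lem:conj}
Let $G$ be a non-elementary hyperbolic group with finite symmetric generating set $X$. There is $D$ such that, for every $y\in G$, some $s\in X$ satisfies $|y\inv sy|\geq2|y|-D$.
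\end{lem}

\begin{proof}
Otherwise there are $y_j\in G$ with $|y_j\inv sy_j|<2|y_j|-j$ for all $s\in X$. Then $|y_j|\to\infty$, and the Gromov products satisfy $(y_j\mid sy_j)_1>(j-1)/2$. A limit point of $(y_j)$ in $\partial G$ is therefore fixed by every $s\in X$. But a non-elementary hyperbolic group fixes no point of its boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dist}]
The upper bound follows from Theorem \ref{thm:crit} and Proposition \ref{prop:split}.

For the lower bound, let the Cayley graph be $\delta$-hyperbolic with $\delta>0$, and let $L$ be accepted by an automaton with $Q$ states. A prefix of a word in $L$ can be completed to a word in $L$ by fewer than $Q$ letters. Hence the path traced by any $w\in L$ stays within distance $Q$ of $P=\pi(L)$.

Let $n>D/2$, and let $y$ be the $\prec$-largest element of the ball of radius $n$ about $1$. If $|u|\leq n$, then $y\inv u\preceq1$. So $d(y\inv,P)>n$. Since $P$ meets $X$, this also shows that $|y|=n$.

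Take $s$ as in Lemma \ref{lem:conj}, and put $g=y\inv sy$. Then $2n-D\leq|g|\leq2n+1$, and in particular $g\neq1$. Replacing $s$ by $s\inv$ if necessary, we may assume that $g\in P$. We have $d(y\inv,1)=n$ and $d(y\inv,g)\leq n+1$, so
$$(1\mid g)_{y\inv}\leq(D+1)/2.$$
Thus a geodesic $[1,g]$ contains a point $x$ within distance $D'$ of $y\inv$, where $D'$ depends only on $D$ and $\delta$.

Let $w\in L$ represent $g$. Its path stays at distance at least $n-Q-D'$ from $x$. On the other hand, by \cite[Proposition III.H.1.6]{BrH}, every point of $[1,g]$ is within $\delta\log_2|w|+1$ of this path. Therefore
$$\Delta_L(2n+1)\geq2^{(n-Q-D'-1)/\delta}.$$
As $\Delta_L$ is non-decreasing, the theorem follows.
\end{proof}

\section{Application to closed hyperbolic $3$-manifolds}\label{sec:anosov}

Let $M$ be as in Theorem \ref{thm:anosov}, and let $G=\pi_1(M)$. By hypothesis, the leaf space of the lifted weak stable foliation is a line. We denote the projection to it by $\rho\colon\widetilde M\to\bR$. The group $G$ acts on $\bR$ by increasing homeomorphisms. This action is well known to make $G$ left-orderable (see \cite{IN}). Our task is to choose an order with a regular cone.

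We use the following standard facts, for which we refer to \cite{Bar,Fen,FH}.
\begin{enumerate}
\item[(A1)] The flow is transitive, since it is $\bR$-covered. So every weak stable leaf is dense in $M$.
\item[(A2)] There is a closed orbit $\gamma$. Its weak stable leaf $\Lambda$ is $\pi_1$-injective, with infinite cyclic fundamental group. Every forward orbit in $\Lambda$ converges to $\gamma$ within $\Lambda$.
\item[(A3)] The strong unstable leaves form a one-dimensional foliation, which is invariant under the flow and transverse to the weak stable foliation.
\end{enumerate}

Fix a Riemannian metric on $M$ and a lift $\widetilde\Lambda$ of $\Lambda$. Let $\xi=\rho(\widetilde\Lambda)$. By (A2), the stabiliser of $\xi$ is an infinite cyclic group $H=\langle h\rangle$. By (A1), the orbit $G\xi$ is dense in $\bR$. By (A3), $\rho$ maps each lifted strong unstable leaf homeomorphically onto an open interval.

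\begin{prop}\label{prop:rel}
There is a finite set $S\subset G$ such that
$$\{g\in G:g\xi>\xi\}=\langle HSH\rangle^+.$$
\end{prop}

\begin{proof}
By (A1) and (A3), the strong unstable arc of length $1$ centred at any point of $M$ crosses $\Lambda$ transversely at an interior point. The arcs centred at nearby points then meet a fixed compact disc in $\Lambda$. As $M$ is compact, there is a compact subset $A$ of the leaf $\Lambda$ which meets every strong unstable arc of length $1$. We enlarge $A$ so that it contains a neighbourhood of $\gamma$ in $\Lambda$.

Choose a compact set $B\subset\widetilde\Lambda$ projecting onto $A$. The preimage of $A$ in $\widetilde M$ is $GB$. Define
$$S=\{g\in G:g\xi>\xi\ \text{ and }\ d(B,gB)\leq2\}.$$
This set is finite, because $G$ acts properly discontinuously on $\widetilde M$. Every element of $\langle HSH\rangle^+$ moves $\xi$ to the right.

For the reverse inclusion, suppose first that $f\xi<f'\xi$ both lie in the image of a single strong unstable leaf. Take the arc of this leaf which runs from $f\widetilde\Lambda$ to $f'\widetilde\Lambda$. Pushing the arc forward by the flow does not change its image under $\rho$. By (A2), we may push it until both endpoints lie in $GB$.

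Every subarc of length $1$ meets $GB$. So we can subdivide the arc at distinct points $p_0,\dots,p_r\in GB$, including its endpoints, into pieces of length at most $2$. Choose $g_i\in G$ with $p_i\in g_iB$. Then $g_i\xi=\rho(p_i)$ is strictly increasing in $i$, so $g_i\inv g_{i+1}\in S$. Also $g_0\in fH$ and $g_r\in f'H$. Hence
$$f\inv f'=(f\inv g_0)(g_0\inv g_1)\cdots(g_{r-1}\inv g_r)(g_r\inv f')\in\langle HSH\rangle^+.$$

Now let $g\xi>\xi$. The images of the strong unstable leaves form an open cover of the interval $[\xi,g\xi]$. Since $G\xi$ is dense, there are $f_0=1,f_1,\dots,f_n=g$ such that each pair $f_j\xi<f_{j+1}\xi$ lies in one such image. Multiplying the elements $f_j\inv f_{j+1}$ gives $g\in\langle HSH\rangle^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
The set
$$P=\{g\in G:g\xi>\xi\}\cup\langle h\rangle^+$$
is a positive cone. Write $S=\{s_1,\dots,s_r\}$. By Proposition \ref{prop:rel}, $P$ is represented by the regular expression
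$$\bigl((h\mid h\inv)^*\,(s_1\mid\dots\mid s_r)\,(h\mid h\inv)^*\bigr)^+\ \cup\ h^+.$$

Every integral surgery on the figure-eight knot is obtained by surgery on a closed orbit of a suspension Anosov flow. Fenley \cite[Theorem 2.7]{Fen} showed that the resulting Anosov flows are $\bR$-covered. Their foliations are transversely orientable; see also \cite[Section 3]{IN}. For $|n|\geq5$, the manifold is hyperbolic by Thurston \cite[Chapter 4]{Thu}. Its first homology has order $|n|$, so we obtain infinitely many groups.
\end{proof}

\section*{Conclusions}

Hyperbolicity does not prevent a positive cone from being regular, or from having any finite rank $k\geq2$. It does force exponential distortion, and this bound is attained. Two questions remain open here. We have not shown that a closed hyperbolic $3$-manifold group can have a finitely generated positive cone, as Theorem \ref{thm:anosov} gives only regularity. We also do not know the least possible distortion of a regular positive cone language among all acylindrically hyperbolic groups.

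\begin{thebibliography}{AABR}

\bibitem[Adi]{Adi} S. I. Adian, \emph{Defining relations and algorithmic problems for groups and semigroups}, Trudy Mat. Inst. Steklov. 85 (1966).

\bibitem[AABR]{AABR} J. Alonso, Y. Antol\'in, J. Brum and C. Rivas, \emph{On the geometry of positive cones in finitely generated groups}, J. London Math. Soc. 106 (2022). arXiv:2001.10286.

\bibitem[ARS]{ARS} Y. Antol\'in, C. Rivas and H. L. Su, \emph{Regular left-orders on groups}, J. Comb. Algebra 6 (2022). arXiv:2104.04475.

\bibitem[Bar]{Bar} T. Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems 15 (1995), 247--270.

\bibitem[BeH]{BH} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992), 1--51.

\bibitem[BrH]{BrH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

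\bibitem[Bri]{Bri} P. Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000), 1071--1089.

\bibitem[Cal]{Cal} D. Calegari, \emph{Problems in foliations and laminations of 3-manifolds}, Proc. Sympos. Pure Math. 71 (2003).

\bibitem[CP]{CP} A. H. Clifford and G. B. Preston, \emph{The algebraic theory of semigroups}, Vol. I, Amer. Math. Soc., 1961.

\bibitem[Deh]{Deh} P. Dehornoy, \emph{Monoids of $O$-type, subword reversing, and ordered groups}, J. Group Theory 17 (2014). arXiv:1204.3211.

\bibitem[DD]{DD} T. V. Dubrovina and N. I. Dubrovin, \emph{On braid groups}, Sb. Math. 192 (2001), 693--703.

\bibitem[Fen]{Fen} S. R. Fenley, \emph{Anosov flows in 3-manifolds}, Ann. of Math. 139 (1994), 79--115.

\bibitem[FH]{FH} T. Fisher and B. Hasselblatt, \emph{Hyperbolic flows}, European Math. Soc., 2019.

\bibitem[HS]{HS} S. Hermiller and Z. \v{S}uni\'c, \emph{No positive cone in a free product is regular}, Internat. J. Algebra Comput. 27 (2017). arXiv:1609.06288.

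\bibitem[IN]{IN} K. Ichihara and Y. Nakae, \emph{Integral left-orderable surgeries on genus one fibered knots}, arXiv:2003.11801.

\bibitem[Ito]{Ito} T. Ito, \emph{Construction of isolated left orderings via partially central cyclic amalgamation}, Tohoku Math. J. 68 (2016). arXiv:1107.0545.

\bibitem[Nav]{Nav} A. Navas, \emph{A remarkable family of left-ordered groups: central extensions of Hecke groups}, J. Algebra 328 (2011), 31--42.

\bibitem[Su20]{Su20} H. L. Su, \emph{Formal language convexity in left-orderable groups}, Internat. J. Algebra Comput. 30 (2020). arXiv:1905.13001.

\bibitem[Su25]{Su25} H. L. Su, \emph{A toolbox for left-orders of low complexity}, PhD thesis, Universidad Aut\'onoma de Madrid, 2025. arXiv:2512.07035.

\bibitem[Su26]{Su26} H. L. Su, \emph{Finitely generated positive cones in $F_n\times\bZ$}, arXiv:2608.31103.

\bibitem[Thu]{Thu} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

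\end{thebibliography}

\end{document}
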